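\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper, margin=2cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OK}{\mathcal{O}_K}
\newcommand{\Ov}{\mathcal{O}_K^{\vee}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Nm}{\operatorname{N}}
\newcommand{\disc}{\operatorname{disc}}
\newcommand{\rd}{\operatorname{rd}}
\newcommand{\covol}{\operatorname{covol}}
\newcommand{\rank}{\operatorname{rank}}
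\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\pr}[1]{\textup{(\ref{#1})}}

\begin{document}

\title[Ranks of universal quadratic forms tend to infinity with the degree]
{Ranks of universal quadratic forms\\ tend to infinity with the degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for every $r$ the totally real number fields with a universal quadratic lattice of rank $r$ have bounded degree. The lattice need not be classical or free. The main step shows that, over fields of bounded root discriminant and large degree, a lattice twisted by a random point of the unit torus corrects Gaussian noise up to the limit predicted by volume.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

Let $K$ be a totally real number field of degree $d$ and root discriminant $\rd_K=\disc_K^{1/d}$. A totally positive definite quadratic $\OK$-lattice is \emph{universal} if all totally positive integers of $K$ occur among its values. Such lattices exist by Hsia--Kitaoka--Kneser \cite{HKK}, and we write $m(K)$ for their least rank. Only the values of the quadratic form are required to be integral, so a lower bound for $m(K)$ applies to all universal forms, classical or not.

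In a fixed degree, $m(K)$ is known to be large for many fields. This was proved for real quadratic fields by Blomer--Kala \cite{BK} and Kala--Yatsyna--\.Zmija \cite{KYZ}, and in degrees divisible by $2$ or $3$ by Kala \cite{Ka}. Recently Yatsyna \cite{Ya2} found cyclic fields of every degree with $m(K)\gg_d\disc_K^{1/4}$, and Oller \cite{Ol} obtained the same bound for primitive fields whose codifferent has a totally positive generator. Both use the trace method of \cite{Ya1}, which needs a totally positive element of very small norm in the codifferent. Some restriction is necessary, since Kim \cite{Ki} found infinitely many real quadratic fields with $m(K)\le8$.

Much less is known for all fields at once. Siegel \cite{Si} showed that a sum of squares is universal only over $\Q$ and $\Q(\sqrt5)$. Kitaoka conjectured that only finitely many fields have a universal classical ternary form. Kala--Yatsyna \cite{KY} proved this in each fixed degree, so what remained was to bound the degree, and Kala--Kominers--Oller--Yatsyna \cite{KKOY} have now settled the conjecture by arguments specific to rank $3$. We will show that the degree is bounded in every rank.

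\begin{theorem}\label{thm:main}
For every $r$ there is $d_0(r)$ such that $m(K)>r$ for every totally real number field $K$ of degree greater than $d_0(r)$.
\end{theorem}

The proof uses compactness and gives no value for $d_0(r)$. The theorem removes the restriction to a fixed degree from several finiteness statements.

\begin{corollary}\label{cor:finite}
Each of the following sets of totally real number fields $K$ is finite:
\begin{enumerate}
\item\label{cor:rd} those with $m(K)\le r$ and $\rd_K\le C$, for given $r$ and $C$,
\item\label{cor:lift} those containing $F$ for which $L\otimes\OK$ is universal, for a given totally real number field $F$ and a given totally positive definite $\cO_F$-lattice $L$,
\item\label{cor:four} those of odd degree with a universal lattice of rank $4$.
\end{enumerate}
\end{corollary}

The hardest case of Theorem \ref{thm:main} is that of non-classical lattices over fields of bounded root discriminant, such as the layers of a class field tower. There all the relevant quantities are exponential in $d$, and the constants decide the outcome. We obtain the right constant from the following theorem. Embed a lattice $L$ of rank $r$ in $(\R^r)^d$, and for $x\in\R^d$ let $\Lambda_x$ be obtained from $L$ by multiplying the $j$-th block by $e^{-x_j}$. This depends only on $x$ modulo the group $\Gamma$ of logarithms of squares of units. The \emph{unit torus} $\T=\{x:\sum_jx_j=0\}/\Gamma$ is compact, and we give it the Haar probability measure.

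\begin{theorem}\label{thm:capacity}
Let $K$ run through totally real fields with $d\to\infty$ and $\rd_K$ bounded, and let $L$ be a totally positive definite quadratic $\OK$-lattice of fixed rank. Let $\sigma>0$ satisfy
\[
\sigma^2<\liminf\frac{\rd_K}{4\pi e}.
\]
Then for all $x\in\T$ outside a set of measure $o(1)$, a centred Gaussian vector with covariance $\sigma^2I$ lies in the Voronoi cell of $\Lambda_x$ with probability $1-o(1)$.
\end{theorem}

For $L=E_8\otimes\OK$, a comparison of volumes shows that $4\pi e$ is optimal. In the language of coding theory, these lattices achieve the Poltyrev capacity \cite{Po}. Vehkalahti--Luzzi \cite{VL} had shown that lattices from class field towers come within a constant of capacity. Note that Theorem \ref{thm:capacity} concerns a single torus orbit, with no average over the class group.

\medskip

We now describe the argument, first for bounded $\rd_K$. Reduce a random vector modulo $\Lambda_x$, and ask what can be recovered about its $j$-th block. As $\T$ is compact, each of the other blocks has influence $O(1/d)$ on the answer. As $\T$ has volume $e^{O(d)}$ in the Euclidean metric, the answer must then repeat when the $j$-th block is rescaled (Proposition \ref{prop:recur}). This forces a zero--one law (Proposition \ref{prop:local}), which gives Theorem \ref{thm:capacity} and also shows that totally positive integers are as plentiful as volume predicts (Proposition \ref{prop:cone}). By Proposition \ref{prop:theta}, $L$ has too few vectors to represent them once $\rd_K>60.83$. The margin is narrow but sufficient, because Odlyzko's unconditional bound gives $\liminf\rd_K\ge4\pi e^{1+\gamma}=60.839\ldots$. Fields with $\rd_K\to\infty$ are treated by a separate counting argument in Section \ref{sec:large}.

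The idea that equal influences lead to capacity comes from the work on Reed--Muller codes of Kudekar et al.\ \cite{KKM} and Reeves--Pfister \cite{RP}. The rescaled measures in Section \ref{sec:local} are modelled on the fractal distributions of Hochman \cite{Ho}. Gaussian widths were related to estimation errors, as they are in Section \ref{sec:theta}, by Zadik \cite{Za}.

\section{Preliminaries}\label{sec:prelim}

We work with a sequence of totally real fields $K$ with $d\to\infty$, and the rank $r$ is fixed. Implied constants do not depend on the field, and \emph{w.h.p.} means with probability $1-o(1)$. We write $\sigma_1,\dots,\sigma_d$ for the embeddings of $K$ and put
\[
S=\disc_K^{1/(2d)}=\sqrt{\rd_K}.
\]
In $\R^d$ the ring $\OK$ has covolume $S^d$. The codifferent $\Ov$ is its dual lattice, and $|\Nm\delta|\ge S^{-2d}$ for non-zero $\delta\in\Ov$. For $x\in\R^d$ let $\bar x$ be the mean of the $x_j$, and for $t\in\R$ let $x+t=(x_j+t)_j$. We write $t^\pm=\max(\pm t,0)$, and $H$ for Shannon entropy.

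A \emph{quadratic $\OK$-lattice} $(L,Q)$ of rank $r$ is a finitely generated $\OK$-module spanning $K^r$, with a quadratic form satisfying $Q(L)\subseteq\OK$. All our lattices are totally positive definite. The bilinear form with $B(v,v)=Q(v)$ satisfies $2B(L,L)\subseteq\OK$. We embed $L$ in $(\R^r)^d$ by $v\mapsto(v_j)_j$, so that $\ip{v_j,w_j}=\sigma_j(B(v,w))$ and $\alpha\in K$ acts on $v_j$ by $\sigma_j(\alpha)$. Gram determinants of $2B$ are integral. Hence for $K$-linearly independent $v^1,\dots,v^k\in L$, and for a submodule $M\subseteq L$ of rank $k$,
\begin{equation}\label{eq:gram}
\prod_j|v^1_j\wedge\dots\wedge v^k_j|\ge2^{-kd/2},\qquad \covol M\ge(S/\sqrt2)^{kd}.
\end{equation}
We will combine such bounds with the following observation on positive numbers $a_1,\dots,a_d$:
\begin{equation}\label{eq:few}
\text{if }\prod_ja_j\ge e^{-O(d)}\text{ and }\sum_j(\log a_j)^+=O(d),\text{ then }\#\{j:a_j<\varepsilon\}\ll\frac d{\log(1/\varepsilon)}.
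\end{equation}
For a lattice $\Lambda\subset\R^n$, $y\in\R^n$ and $s>0$, Poisson summation gives
\begin{equation}\label{eq:poisson}
\sum_{v\in\Lambda}e^{-s|v-y|^2/2}\le\sum_{v\in\Lambda}e^{-s|v|^2/2},\qquad \sum_{v\in\Lambda}e^{-s|v|^2/2}\ge\frac{(2\pi/s)^{n/2}}{\covol\Lambda}.
\end{equation}
By the first inequality, a random $v\in\Lambda$ with weights $e^{-s|v|^2/2}$ satisfies $\E e^{\ip{y,v}}\le e^{|y|^2/(2s)}$. In particular $\E|v|^2\le n/s$.

\section{Recurrence on the unit torus}\label{sec:recur}

In Sections \ref{sec:recur}--\ref{sec:bounded} we assume that $S$ is bounded. The regulator is at most $S^d(d\log S)^{d-1}/(d-1)!$ by \cite[Thm. 6.5]{Le}, and a totally real unit other than $\pm1$ has Weil height at least $\frac12\log\frac{1+\sqrt5}2$ by \cite{Sc}. Therefore
\begin{equation}\label{eq:units}
\covol\Gamma\le e^{O(d)},\qquad |y|\gg\sqrt d\quad\text{for }0\ne y\in\Gamma.
\end{equation}
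In this section we will show that a function on $\R^d/\Gamma$ that depends weakly on all coordinates but one is almost periodic in the remaining one. Let $\ee_1,\dots,\ee_d$ be the standard basis.

\begin{proposition}\label{prop:recur}
Fix $\varepsilon>0$ and a non-decreasing function $\omega$ with $\omega(s)\to0$ as $s\to0$ and $\omega(s)\ll1+s$. For each $j$ in a set $J$ of at least $\varepsilon d$ indices, let $F_j$ be a function from $\R^d/\Gamma$ to a real Hilbert space, of $L^2$-norm at most $1$. Put $D_j(y)=\|F_j(\cdot+y)-F_j\|^2$, and assume that for all $s>0$
\begin{equation}\label{eq:infl}
D_j(s\ee_j)\le\omega(s),\qquad D_j(s\ee_i)\le\omega(s)/d\quad(i\ne j).
\end{equation}
Then there are $j\in J$ and $s$ with $1\le s=O(1)$ such that $D_j(s\ee_j)=o(1)$.
\end{proposition}

\begin{proof}
Let $A$ be a large constant and $w\in\R^d$ a centred Gaussian vector with covariance $A^2I$. Let $w'$ be a copy of $w$, conditionally independent of $w$ given the class modulo $\Gamma$, and put $y=w-w'\in\Gamma$. We will take $s=|y_j|$.

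We first choose $j$. In this paragraph the implied constants do not depend on $A$. By \eqref{eq:units}, the class of $w$ lies w.h.p.\ in a set of volume $e^{O(d)}$, so the density of this class, evaluated at $w$, is w.h.p.\ at least $e^{-O(d)}$. Given such a $w$, each value of $y$ has probability at most $e^{O(d)}A^{-d}$. Also $|y|\le3A\sqrt d$ w.h.p. By \eqref{eq:units} and ball packing, at most $e^{O(d)}A^{(1-\varepsilon/2)d}$ elements of $\Gamma$ of length at most $3A\sqrt d$ have $\varepsilon d/2$ or more coordinates in $(-1,1)$. For large $A$ it follows that w.h.p.\ $y$ has fewer than $\varepsilon d/2$ such coordinates. Moreover w.h.p.\ at most $\varepsilon d/4$ coordinates exceed $A'=6A/\sqrt\varepsilon$ in absolute value. So for some $j\in J$ we have $1\le|y_j|\le A'$ with probability at least $1/5$.

By Bochner's theorem, $\varphi(u)=\ip{F_j(\cdot+u),F_j}$ equals $\int\cos\ip{\xi,u}\,d\nu(\xi)$ for a symmetric measure $\nu$ of mass at most $1$. Averaging \eqref{eq:infl} over $s\in[0,T]$ gives
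\[
\int\min(1,T^2\xi_i^2)\,d\nu\ll\omega(T)/d\qquad(i\ne j).
\]
Let $\xi^\circ$ denote $\xi$ with its $j$-th coordinate replaced by $0$. Taking $T$ small and summing over $i$ shows that $|\xi^\circ|$ is tight under $\nu$. For $T\ge1$, the sum of the $\xi_i^2$ with $i\ne j$ and $|\xi_i|\le1/T$ has integral $O(1/T)$. Also, the pairs $(\xi,\xi')$ with $|\xi_i|,|\xi'_i|>1/T$ for some $i\ne j$ have measure $O(T^2/d)$. Hence $\ip{\xi^\circ,\xi'^\circ}\to0$ in $\nu\otimes\nu$-measure.

Put $c(\xi)=\exp(-A^2|\xi^\circ|^2/2)$. For fixed $t$, the random variable $\varphi(w^\circ+t\ee_j)$ has mean
$\psi(t)=\int\cos(t\xi_j)c(\xi)\,d\nu$, and its variance is at most
\[
\iint|c(\xi-\xi')-c(\xi)c(\xi')|\,d\nu\,d\nu=o(1).
\]
By \eqref{eq:infl} these functions of $t$ are equicontinuous. So w.h.p.\ $\varphi(w^\circ+t\ee_j)=\psi(t)+o(1)$ for all $|t|\le A'$, and the same holds for $w'$. Since $\varphi$ is $\Gamma$-periodic, $\varphi(w^\circ)=\varphi(w'^\circ-y_j\ee_j)$. Thus there is $s\in[1,A']$ with
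\[
\psi(0)-\psi(s)=\int(1-\cos s\xi_j)\,c(\xi)\,d\nu=o(1).
\]
As $|\xi^\circ|$ is tight, we may drop the factor $c(\xi)$, and the integral becomes $D_j(s\ee_j)/2$.
\end{proof}

\section{A zero--one law}\label{sec:local}

Fix $t_0<t_1$, and give $\Omega=\{x\in\R^d/\Gamma:t_0\le\bar x\le t_1\}$ Haar measure $1$. Let $g$ be one of the following densities on $\R^r$:
\begin{itemize}
\item the standard Gaussian density,
\item for $r=1$, the convolution of the Gamma density $(\pi y)^{-1/2}e^{-y}$ on $y>0$ with a centred Gaussian density of fixed variance $\sigma_0^2$.
\end{itemize}
Choose $x\in\Omega$ and $j\in\{1,\dots,d\}$ uniformly, and let $z=(z_1,\dots,z_d)$ have independent blocks of density $g$. In this section we will determine the shape of the measure
\[
\mu_j=\sum_{v\in\Lambda_x}\Bigl(\prod_{i\ne j}g(z_i+v_i)\Bigr)\delta_{v_j}
\]
on $\R^r$. It does not depend on $z_j$.

Let $\kappa$ be the probability density proportional to $e^{-|v|}$. Let $\mathcal P$ be the space of non-zero measures $\mu$ on $\R^r$ with $\int\kappa\,d\mu<\infty$, taken up to scalars, and metrized by weak convergence of the normalized measures $\kappa\mu$. Translations, and dilations $\mu\mapsto e^s\mu$ of $\R^r$ by $e^s\ge1$, act continuously on $\mathcal P$. For $f\in\{g,\kappa\}$, let $\mu^{f,y}$ be the probability measure proportional to $f(y+v)\,d\mu(v)$. It is continuous in $(\mu,y)$, because $f(y+\cdot)/\kappa$ is positive and bounded. The Lebesgue measures on linear subspaces of $\R^r$, including $\delta_0$, form a compact subset $\mathcal G\subset\mathcal P$.

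\begin{lemma}\label{lem:noise}
Let $\zeta$ have density $g$. For $s>0$ there is an independent $\eta_s$ with a positive density such that $\zeta'=e^{-s}\zeta+\eta_s$ has density $g$. The operator $T_sf(\zeta)=\E[f(\zeta')\mid\zeta]$ on $L^2(g)$ is compact, and $T_s\to1$ strongly as $s\to0$.
\end{lemma}

\begin{proof}
In the Gaussian case $T_s$ is the Ornstein--Uhlenbeck semigroup. In the other case put $c=e^{-s}$. Comparing characteristic functions, we may take for $\eta_s$ the sum of a Gaussian of variance $\sigma_0^2(1-c^2)$ and a compound Poisson variable with L\'evy density $(e^{-u}-e^{-u/c})/(2u)$ on $u>0$. Its density satisfies
\[
\eta(u)\ll\exp\Bigl(-\frac23u^+-\frac{(u^-)^2}{2\sigma_0^2(1-c^2)}\Bigr).
\]
Up to polynomial factors, $g=e^{-V}$ with $V(y)=y^++(y^-)^2/(2\sigma_0^2)$. By convexity,
\[
V(cy+u)\le cV(y)+u^++\frac{(u^-)^2}{2\sigma_0^2(1-c)}.
\]
Hence the squared Hilbert--Schmidt norm $\iint g(y)\eta(u)^2g(cy+u)^{-1}\,dy\,du$ of $T_s$ is finite. Strong convergence holds because the $T_s$ are contractions and $\eta_s\to0$ in probability.
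\end{proof}

Let $G(\mu)$ be the function $(y,k)\mapsto\int\exp(\sqrt{-1}\ip{k,y+v})\,d\mu^{\kappa,y}(v)$. Then $G$ is a continuous injection of $\mathcal P$ into the unit ball of $L^2(\kappa\otimes\kappa)$. Define $F_j(x)=G(\mu_j)$ for $x\in\Omega$ and $F_j(x)=0$ otherwise, regarded as a square-integrable function of $(z,y,k)$.

\begin{lemma}\label{lem:infl}
The laws of the $\mu_j$ in $\mathcal P$ form a tight family, and the functions $F_j$ satisfy \eqref{eq:infl} with an $\omega$ as in Proposition \ref{prop:recur}.
\end{lemma}

\begin{proof}
Replace $z_j$ by an independent $y$ of density $\kappa$, and resample the resulting vector given its class modulo $\Lambda_x$. The new $j$-th block is $y+v$, where $v$ has conditional law $\mu_j^{\kappa,y}$. Both $y$ and $y+v$ have density $\kappa$, and $\mu_j^{\kappa,0}\le e^{2|y|}\mu_j^{\kappa,y}$. This proves tightness. Replacing $x$ by $x-s\ee_j$ replaces $\mu_j$ by $e^s\mu_j$, so tightness and continuity give the first part of \eqref{eq:infl}.

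Let $i\ne j$. By the above, $G(\mu_j)(y,k)$ is the conditional expectation of $\exp(\sqrt{-1}\ip{k,y})$ given the class modulo $\Lambda_x$. Now replace $x$ by $x+s\ee_i$ and $z_i$ by $e^{-s}z_i+\eta_s$. The new class is a function of the old class and of $\eta_s$. So the mean square change of $G(\mu_j)$ is $\Psi(x)-\Psi(x+s\ee_i)$, where $\Psi(x)=\E_z\|G(\mu_j)\|^2\in[0,1]$. The integral of this over $\Omega$ is $O(s/d)$, since $\Omega$ and $\Omega+s\ee_i$ differ by a set of that measure. With $F=F_j$, $F^s=F(\cdot+s\ee_i)$ and $T_s$ acting on the variable $z_i$, we obtain
\begin{equation}\label{eq:mart}
\|F-T_sF^s\|^2\ll s/d,\qquad \|F\|^2-\|T_sF\|^2=\|F^s\|^2-\|T_sF^s\|^2\ll s/d.
\end{equation}

Let $F^0$ be $F$ minus its mean in $z_i$. The compact operator $T_1$ preserves the norm of constants only, so it has norm less than $1$ on functions of mean zero. Thus $\|F^0\|^2\ll1/d$. By \eqref{eq:mart} also $\|(1-T_t^*T_t)F^0\|^2\ll t/d$ for all $t>0$. Therefore
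\[
\|F^s-F\|\le\|F-T_sF^s\|+\|(1-T_s)F^0\|\ll d^{-1/2}\bigl(\sqrt s+\sqrt t+\|(1-T_s)T_t^*T_t\|\bigr).
\]
For fixed $t$ the last norm is at most $2$, and it tends to $0$ with $s$ by Lemma \ref{lem:noise}. This gives the second part of \eqref{eq:infl}.
\end{proof}

\begin{proposition}\label{prop:local}
The distance from $\mu_j$ to $\mathcal G$ tends to $0$ in probability.
\end{proposition}

\begin{proof}
Otherwise, along a subsequence, there are $\varepsilon d$ indices $j$ for which the distance is at least $\varepsilon$ with probability at least $\varepsilon$. Choose one of them, and $s$, by Proposition \ref{prop:recur}. Passing to a further subsequence, we may assume that $s$ converges and that $\mu_j$ converges in law to a random $\mu\in\mathcal P$. Then $\mu\notin\mathcal G$ with positive probability. Since $G$ is injective, $e^s\mu=\mu$ almost surely, where now $s\ge1$ is the limit.

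The resampling in the proof of Lemma \ref{lem:infl} translates $\mu_j$ by $-v$ and preserves its law. This property passes to the limit. Hence almost surely, for $\mu$-almost every $v$, the point $\mu\in\mathcal P$ is also fixed by the dilation with ratio $e^s$ and centre $v$. Composing the two dilations, we see that $\mu$ is fixed by the translation by $(e^s-1)v$, and by its conjugates $e^{-ns}(e^s-1)v$ for $n\ge1$. The translations fixing $\mu$ form a closed group, which therefore contains $\R v$.

So $\mu$ is carried by a subspace whose translations multiply $\mu$ by scalars. It is then an exponential function times Lebesgue measure on this subspace, and $e^s\mu=\mu$ forces the exponential to be constant. Thus $\mu\in\mathcal G$ almost surely, a contradiction.
\end{proof}

\section{Fields of bounded root discriminant}\label{sec:bounded}

We keep the notation of Section \ref{sec:local}, and apply the zero--one law to each of the two densities. Let $z'$ be a copy of $z$, conditionally independent of $z$ given $z+\Lambda_x$, and put $\lambda=z'-z\in\Lambda_x$. Given $x$ and $z$, the block $\lambda_j$ has law $\mu_j^{g,z_j}$.

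\begin{proposition}\label{prop:decode}
If $g$ is Gaussian and $e^{t_1}<\liminf S/\sqrt{4\pi e}$, then $\lambda=0$ w.h.p.
\end{proposition}

\begin{proof}
Put $\rho=\E[z\mid x,\,z+\Lambda_x]$. Let $P_j$ be the orthogonal projection onto a subspace whose Lebesgue measure is nearest to $\mu_j$, chosen as a measurable function of $\mu_j$, and write $P_j^\perp=1-P_j$. The map $(\mu,y)\mapsto y+\int v\,d\mu^{g,y}(v)$ is continuous, and $\rho_j$ has bounded fourth moment. So Proposition \ref{prop:local} gives
\begin{equation}\label{eq:rho}
\E|\rho_j-P_j^\perp z_j|^2=o(1).
\end{equation}

We first show that $P_j$ hardly depends on $z$. Fix $s>0$ and let $\tilde z=e^{-s}z+\eta$ be standard Gaussian, with $\eta$ independent of $z$. Define $\tilde\rho$ and $\tilde P_j$ from $(x+s,\tilde z)$. Since $\tilde\rho$ is a function of $x$, $z+\Lambda_x$ and $\eta$, we have $\E\ip{z_j-\rho_j,\tilde\rho_j}=0$. Insert \eqref{eq:rho} for both $\Omega$ and $\Omega+s$. As the projections are independent of $(z_j,\tilde z_j)$, we get $\E\operatorname{tr}(P_j\tilde P_j^\perp)=o(1)$. So w.h.p.\ either $\rank\tilde P_j>\rank P_j$ or $\|\tilde P_j-P_j\|=o(1)$. The sets $\Omega$ and $\Omega+s$ differ by measure $O(s)$, whence
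\[
\E\|\tilde P_j-P_j\|\le\E(\rank\tilde P_j-\rank P_j)+o(1)\le O(s)+o(1).
\]
Two copies of $z$ that are conditionally independent given $\tilde z$ have correlation $e^{-2s}$, and their projections differ by $O(s)+o(1)$ in mean. Take $e^{-2s}=\cos(\pi/2N)$, so that $s\ll N^{-2}$, and rotate $z$ into an independent copy $z^*$ in $N$ equal steps. This gives $\E\|P_j(z)-P_j(z^*)\|\le O(1/N)+o(1)$ for every $N$.

Consequently, for $x$ outside a set of measure $o(1)$, there is a non-random block diagonal projection $P=\bigoplus_jP_j$ with $\E|\rho-P^\perp z|^2=o(d)$. Fix such an $x$ for each field. Since $z$ and $z'$ have the same $\rho$, we get $\E|P^\perp\lambda|^2=o(d)$. So, if $\varepsilon\to0$ slowly, $\lambda$ lies w.h.p.\ in
\[
\mathcal A=\{v\in\Lambda_x:\ |v|^2\le5rd,\ |P^\perp v|^2\le\varepsilon d\}.
\]
It suffices to show that $\mathcal A=\{0\}$. Suppose not, and choose a basis $v^1,\dots,v^k\in\mathcal A$ of its $K$-span $V$. Put $\Lambda'=\Lambda_x\cap V$, and let $\Pi=\bigoplus_j\Pi_j$ be the projection onto the real span of $V$. For a random $j$, the lengths $|v^a_j|$ are tight, $P_j^\perp v_j^a\to0$ in probability, and $|v^1_j\wedge\dots\wedge v^k_j|^{-1}$ is tight by \eqref{eq:gram} and \eqref{eq:few}. Hence $P_j^\perp\Pi_j\to0$ in probability, and $\E|\Pi\rho|^2=o(d)$.

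Let $p$ be the density of $\Pi z$ modulo $\Lambda'$. If $z''$ is resampled from $z+\Lambda'$, then $-\nabla\log p(\Pi z)=\E[\Pi z''\mid z]$. As $\lambda\in\Lambda'$ w.h.p., we can arrange that $z''=z'$ w.h.p., and then $\E|z''-z'|^2=o(d)$. Since $\Pi\rho=\E[\Pi z'\mid z]$, it follows that $\int|\nabla\sqrt p|^2=o(d)$.

Let $\xi\ne0$ be in the dual lattice of $\Lambda'$. For each $a$ the vector $(\ip{\xi_j,v^a_j})_j$ lies in $\Ov$, and for some $a$ it is non-zero. The inequality of arithmetic and geometric means gives $|\xi||v^a|\ge dS^{-2}$, so $|\xi|^2\gg d$. By Parseval's identity, $\sqrt p$ is therefore within $o(1)$ of a constant in $L^2$. Thus $\Pi z$ is equidistributed modulo $\Lambda'$, up to $o(1)$ in total variation. But $\Pi z$ lies w.h.p.\ in a ball of volume $(2\pi e+o(1))^{kd/2}$, which is exponentially smaller than $\covol\Lambda'\ge(Se^{-t_1}/\sqrt2)^{kd}$. This is a contradiction.
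\end{proof}

\begin{proposition}\label{prop:cone}
If $b>\limsup S$ and $x\in\T$ is uniform, then in probability
\[
\sum_{\alpha\in\OK,\ \alpha\succ0}\exp\Bigl(-\frac1b\sum_je^{-x_j}\sigma_j(\alpha)\Bigr)\longrightarrow\infty.
\]
\end{proposition}

\begin{proof}
Take $L=\OK$ with $Q(v)=v^2$, and $\limsup S<e^{t_0}<e^{t_1}=b$. Then $\covol\Lambda_x\le e^{-\delta d}$ on $\Omega$ for some $\delta\in(0,1)$. It suffices to show, for uniform $x\in\Omega$, that $\Sigma=\sum_v\exp(-\sum_jv_j)$ tends to infinity in probability, where $v\in\Lambda_x$ runs over the vectors with positive coordinates. Let $\chi\in\R^d$ have independent coordinates with the Gamma density of Section \ref{sec:local}. We will use two properties of this density: its convolution square is $e^{-y}$, and its differential entropy $\frac12(1+\log\pi-\gamma-2\log2)=0.09\ldots$ is positive.

Let $g$ be the second density of Section \ref{sec:local}, so that $z$ is $\chi$ plus a Gaussian vector, and let $p$ be the density of $z$ modulo $\Lambda_x$. The entropy of $g$ is also positive, so w.h.p.\ $\prod_jg(z_j)$ is exponentially small, while $p(z)\ge1$ w.h.p. Hence $\lambda\ne0$ w.h.p. By \eqref{eq:gram} and \eqref{eq:few}, $|\lambda_j|^{-1}$ is tight, which excludes $\delta_0$ in Proposition \ref{prop:local}. So $\mu_j$ tends to Lebesgue measure in probability, and $p(z+y\ee_j)/p(z)\to1$ in probability for each $y\in\R$.

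Choose $\xi$ in the dual lattice of $\Lambda_x$, with probabilities proportional to the squared moduli of the Fourier coefficients of $\sqrt p$. Then
\[
\E\cos(2\pi y\xi_j)=\E\sqrt{p(z+y\ee_j)/p(z)}\to1,
\]
so $\xi_j\to0$ in probability. Moreover $\E|\xi|^2\ll d\int((\sqrt g)')^2\ll d$, and $\prod_j|\xi_j|\ge e^{-O(d)}$ if $\xi\ne0$. By \eqref{eq:few}, $\xi=0$ w.h.p., which means that $p(z)\covol\Lambda_x\to1$ in probability. Non-zero dual vectors have length $\gg\sqrt d$, so the Fourier series of $p$ gives $p\covol\Lambda_x\le e^{O(d)}$ everywhere. Therefore the relative entropy of $z$ modulo $\Lambda_x$ with respect to the uniform measure is $o(d)$ on average over $x$.

By the data processing inequality, passing from $z$ to $\chi$ increases this relative entropy by at most $d$ times the difference between the entropies of $g$ and of the Gamma density. That difference tends to $0$ with $\sigma_0$. So for $x$ outside a set of measure $o(1)$, the relative entropy of $\chi$ modulo $\Lambda_x$ is $o(d)$ as well. For such $x$, the density of $\chi$ modulo $\Lambda_x$ with respect to the uniform measure dominates a function $q$ with $0\le q\le e^{o(d)}$ and mean at least $1/2$.

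Let $\chi'$ be an independent copy of $\chi$, and let $\eta$ have independent exponential coordinates of mean $\beta=\delta/3$. At a non-zero dual vector $\xi$, the characteristic function of $\eta$ has modulus
\[
\prod_j(1+4\pi^2\beta^2\xi_j^2)^{-1/2}\le\Bigl(1+4\pi^2\beta^2\prod_j|\xi_j|^{2/d}\Bigr)^{-d/2}\le e^{-cd}
\]
for some $c>0$. By Fourier expansion, the density at $0$ of $\chi+\chi'+\eta$ modulo $\Lambda_x$, again with respect to the uniform measure, is at least $\frac14-e^{-cd}\|q\|_2^2\ge\frac15$. Each coordinate of $\chi+\chi'+\eta$ has a density that vanishes for $y\le0$ and is at most $e^{-y}/(1-\beta)$. Hence $\Sigma\ge\frac15(1-\beta)^de^{\delta d}\to\infty$.
\end{proof}

\section{Voronoi cells and theta series}\label{sec:theta}

In this section we will show that a lattice with a large Voronoi cell has a small theta series. The value of the constant matters for Theorem \ref{thm:main}.

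\begin{proposition}\label{prop:theta}
Let $\Lambda\subset\R^n$ be lattices with $n\to\infty$ whose non-zero vectors satisfy $|v|^2\gg n$, and whose Voronoi cells have standard Gaussian measure $1-o(1)$. Then for large $n$
\[
\sum_{v\in\Lambda}e^{-|v|^2/4.38}<2.
\]
\end{proposition}

\begin{proof}
Otherwise, along a subsequence, $\sum_ve^{-s|v|^2/2}=2$ for some $s\ge1/2.19$. By Section \ref{sec:prelim}, $\sum_v|v|^2e^{-s|v|^2/2}\le2n/s$, so the terms with $0<|v|^2\le9n$ contribute at least $1/2$. Hence some shell $R\le|v|^2<R+1$ with $R\asymp n$ contains at least $e^{sR/2}/(20n)$ lattice points. Let $X$ be uniform on these points. For an independent standard Brownian motion $B$ put
\[
Y_t=tX+B_t,\qquad m_t=\E[X\mid Y_t],\qquad f(t)=\E|X-m_t|^2/R.
\]
We use two standard facts. The derivative of $H(X\mid Y_t)$ is $-Rf(t)/2$ \cite{GSV}, and $W_t=Y_t-\int_0^tm_u\,du$ is a standard Brownian motion \cite[Thm. 7.12]{LS}.

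By hypothesis $Y_1$ determines $X$ w.h.p., so Fano's inequality gives $H(X\mid Y_1)=o(H(X))$. In particular $s\le1+o(1)$. By \eqref{eq:poisson} and the Gibbs inequality, any $\Lambda$-valued random vector of total variance $V$ has entropy at most $sV/2+\log2$. Thus $H(X\mid Y_t)\le sRf(t)/2+\log2$, and $H(X)=sR/2+o(R)$. Pass to a subsequence along which $s$ and the decreasing functions $f$ converge, and keep the same names for the limits. Then
\[
f(0)=1,\qquad\int_0^1f=s,\qquad\int_t^1f\le sf(t)\quad(0\le t\le1).
\]
It follows that
\begin{equation}\label{eq:f1}
\int_0^tf\ge s(1-e^{-t/s}),\qquad 1-f(t)\le t/s.
\end{equation}

A point $Z$ of the Voronoi cell has $\ip{Z,v}\le|v|^2/2$ for all $v\in\Lambda$. So for any standard Gaussian $Z$ and any random $U\in\Lambda$ with $|U|^2\ll n$, however they are coupled,
\begin{equation}\label{eq:vor}
\E\ip{Z,U}\le\tfrac12\E|U|^2+o(n).
\end{equation}
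First take $U=X$ and $Z=\|f\|_2^{-1}\int_0^1f\,dW$. As $\E\ip{X-m_t,X}=Rf(t)+o(R)$, this gives
\begin{equation}\label{eq:f2}
\int_0^1f^2\le\frac14.
\end{equation}

Next fix $t<1$ with $f(t)>0$. Let $X'$ be a copy of $X$, conditionally independent of it given $Y_t$, and put $U=X-X'$. Up to $o(R)$, we have $\E|U|^2=2Rf(t)$ and $\E\ip{-B_t,U}=tRf(t)$. Construct $\tilde m$ and $\tilde W$ from $X$ and a second, independent Brownian motion, so that $\tilde W$ is independent of $B$. By \eqref{eq:f1}, $\E|\tilde m_u|^2\le Ru/s+o(R)$, and the Cauchy--Schwarz inequality gives
\[
\E\ip{X-\tilde m_u,U}=\E\ip{X-\tilde m_u,X-m_t}\ge Rf(t)w(u)-o(R),\qquad w(u)=1-\sqrt{u/(sf(t))}.
\]
Let $Z$ be $-B_t+\int_0^{sf(t)}w\,d\tilde W$, divided by the square root of $t+\int_0^{sf(t)}w^2=t+sf(t)/6$. Then \eqref{eq:vor} says that $t+sf(t)/6\le1$. Thus
\begin{equation}\label{eq:f3}
f(t)\le6(1-t)/s\qquad(0\le t<1).
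\end{equation}

Finally put $q=e^{1-1/s}$ and $f_0(t)=\max(e^{-t/s},q)$. Then $\int_0^1f_0=s=\int_0^1f$, and $f_0$ is constant on $[1-s,1]$. Integration by parts and \eqref{eq:f1} give $\int_0^1(f-f_0)f_0\ge0$. Using \eqref{eq:f3} on $[1-qs/6,1]$, we get
\[
\int_0^1f^2\ge\int_0^1f_0^2+\int_0^1(f-f_0)^2\ge s\Bigl(\frac{1+q^2}2+\frac{q^3}{18}\Bigr).
\]
Here $s\ge1/2.19$ and $q\ge e^{-1.19}>0.304$, so the right side exceeds $0.5477/2.19>1/4$. This contradicts \eqref{eq:f2}.
\end{proof}

\section{Fields of large root discriminant}\label{sec:large}

Throughout this section $d\to\infty$, $S\to\infty$, and $L$ is universal of rank $r$. We will derive a contradiction by counting lattice points up to factors $S^{o(d)}$. All objects are sequences indexed by the fields, and limits are taken along a fixed non-principal ultrafilter.

A \emph{position} is a vector $x\in\R^d$ of bounded mean, and $\bar x$ now denotes the limit of this mean. For a submodule $M\subseteq L$ put
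\[
M(x)=\{v\in M:|v_j|\le S^{1/2+x_j}\text{ for all }j\},\qquad n_M(x)=\lim\frac{\log|M(x)|}{d\log S}.
\]
Define $\cO(x)\subset\OK$ by the inequalities $|\sigma_j(\alpha)|\le S^{1+x_j}$, and $n_\cO(x)$ accordingly. For a random variable $X$ put $h(X)=\lim H(X)/(d\log S)$. Covering one box by translates of another gives
\begin{equation}\label{eq:cover}
|M(x)|\le e^{O(d)}S^{r\sum_j(x_j-y_j)^+}|M(y)|,
\end{equation}
and the same for $\cO$ with $r=1$. In particular, these counts are finite and do not change if the sides of a box are multiplied by $S^{o(1)}$. We will ignore such factors.

\begin{lemma}\label{lem:sign}
There is a set $I$ of at most $r$ embeddings outside which the units of $K$ take all sign patterns.
\end{lemma}

\begin{proof}
If $Q(v)$ is a unit, the reflection in $v$ preserves $L$. These reflections generate a finite real reflection group of rank at most $r$, so they fall into at most $r$ conjugacy classes. If the reflections in $v$ and $w$ are conjugate, then $Q(v)/Q(w)$ is a square. By universality there are at most $r$ classes of totally positive units modulo squares. Their number is the index of the group of unit signatures in $\{\pm1\}^d$, and the claim follows by linear algebra.
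\end{proof}

\begin{lemma}\label{lem:lower}
For every position $x$ we have $n_\cO(2x)\le n_L(x)$.
\end{lemma}

\begin{proof}
Put $\tau=\log S$. For $y\in\R^d$ and $\alpha\in K$ put $a_j(\alpha)=e^{-2y_j}S^{-1-2x_j}\sigma_j(\alpha)$, and let $\Theta(y)=\sum_{v\in L}\exp(-\sum_ja_j(Q(v)))$. Then $\Theta(0)=e^{O(d)}|L(x)|\le e^{O(d\tau)}$. Applying \eqref{eq:poisson} to $\OK v$ with $Q(v)=1$ gives $\log\Theta(y)\ge\sum_jy_j-O(d\tau)$. So the function
\[
\log\Theta(y)+2\sum_jy_j^--\frac1\tau\sum_jy_j^+
\]
has a minimum, at a point $y$ with $\sum_j|y_j|\ll d\tau$. Comparing it with $y=0$, we get
\begin{equation}\label{eq:min}
\Theta(y)\exp\Bigl(2\sum_jy_j^-\Bigr)\le e^{O(d)}|L(x)|.
\end{equation}

Choose $v\in L$ at random, with weights the terms of $\Theta(y)$. Minimality gives $1/\tau\le2\,\E a_j(Q(v))\le2$ for all $j$. The second moments of $a_j(Q(v))$ are bounded, by Section \ref{sec:prelim}. Hence $a_j(Q(v))\ge1/(4\tau)$ with probability $\gg\tau^{-2}$. A sum $\alpha'$ of $\lceil\tau^3\rceil$ independent values $Q(v)$ therefore has $\E a_j(\alpha')\ll\tau^3$ and $\PP(a_j(\alpha')<1/(4\tau))\le e^{-c\tau}$ for some $c>0$.

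Fix a non-zero value $\alpha_0$ of $\alpha'$ with $\sum_j(\log a_j(\alpha_0))^+\ll d\log\tau$. As $\Nm\alpha_0\ge1$, we have $\sum_j(\log a_j(\alpha_0))^-\ll d\tau$. So the mean of $\sum_j|\log a_j(\alpha_0+\alpha')|$ is $O(d\log\tau+e^{-c\tau}d\tau)$. Thus there is a totally positive $\alpha\in\OK$ with $\sum_j|\log a_j(\alpha)|=o(d\tau)$.

By \eqref{eq:cover}, at least $|\cO(2x)|\exp(-2\sum_jy_j^-)S^{-o(d)}$ integers $\beta$ satisfy $|\sigma_j(\beta)|\le\sigma_j(\alpha)$ for all $j$. Each $2\alpha+\beta$ is represented by a vector with $|v_j|^2\le3\sigma_j(\alpha)$ for all $j$, and there are at most $\Theta(y)S^{o(d)}$ such vectors. Now use \eqref{eq:min}.
\end{proof}

The next proof combines the trace method of \cite{Ya1} with the polynomial method used in \cite{RS}.

\begin{lemma}\label{lem:sharp}
For every position $y$ we have $n_\cO(y)=\bar y^+$.
\end{lemma}

\begin{proof}
The lower bound is the pigeonhole principle of Minkowski and Blichfeldt. For the upper bound we may assume $\bar y=0$, by \eqref{eq:cover}. After lowering $y$ by $o(1)$, Minkowski's theorem gives a non-zero $\delta\in\Ov$ such that $|\sigma_j(\delta)|S^{1+y_j}$ is at most $1$ for all $j$, and at most $S^{-3}$ for $j\in I$. By Lemma \ref{lem:sign} we may multiply $\delta$ by a unit so that $\sigma_j(\delta)>0$ for $j\notin I$. We translate $y$ accordingly, which does not change $|\cO(y)|$.

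Let $v\ne w$ lie in $L(y/2)$. The integer $\Tr(\delta Q(v-w))$ has absolute value at most $4d$. It is not zero, as otherwise all conjugates of $\delta Q(v-w)\in\Ov$ would be at most $4rS^{-3}<S^{-2}$ in absolute value. So the polynomial $w\mapsto\prod_{0<|k|\le4d}(\Tr(\delta Q(v-w))-k)$ vanishes at every point of $L(y/2)$ except $v$. These polynomials are linearly independent, of degree at most $16d$ in $rd$ variables. Hence $|L(y/2)|\le2^{(r+16)d}$, and Lemma \ref{lem:lower} gives $n_\cO(y)=0$.
\end{proof}

For $u\in L\smallsetminus\{0\}$ define $e(u)$ by $\prod_j|u_j|=S^{(1/2+e(u)+o(1))d}$. The map $v\mapsto2B(v,u)$ sends $M(x)$ into a box $\cO(y)$ with $\bar y=\bar x+e(u)$. So the last two lemmas give
\begin{equation}\label{eq:kernel}
n_L(x)\ge2\bar x,\qquad n_M(x)\le n_{M\cap u^\perp}(x)+(\bar x+e(u))^+.
\end{equation}
Taking $u\in M(x)$ and using induction on the rank, we see that $n_M(x)=0$ if $\bar x\le0$.

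If $X,X'$ are independent and uniform on $M(x)$, and $N=S^{b+o(1)}$ is a positive integer, then
\begin{equation}\label{eq:convex}
n_M(x+b)\ge h(X+NX')\ge h(X\bmod NM)+h(X')\ge2n_M(x)-n_M(x-b).
\end{equation}
In particular $a\mapsto n_M(x+a)$ is convex.

Given a position $y$, rescale the blocks so that $M(y)$ is defined by $|v_j|\le1$. For a set $J$ of indices, with indicator vector $1_J$, let $[Z]_J=(\lfloor Z_j\rfloor)_{j\in J}$, where the integer part is taken in each coordinate. If $W\ge0$ and $Z$ takes values in $M(y+W)$, then
\begin{equation}\label{eq:round}
h(Z)-n_M(y+W-W1_J)\le h([Z]_J)\le n_M(y+W)-n_M(y+W-W1_J).
\end{equation}
Indeed, each value of $[Z]_J$ confines $Z$ to a translate of $M(y+W-W1_J)$, and well-separated values give disjoint translates.

We now construct vectors $Z$ for which $h([Z]_J)$ is large. Fix $k\in\{1,2\}$, $W>0$ and $0<\theta<1/4$, and an integer $n=W\log_2S+O(1)$. For $l\le k$ let $X^l$ be uniform on a set $A_l\subseteq M(y)$. Put
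\[
Z=\sum_{i=0}^{n-1}2^iZ_i\in M(y+W),
\]
where $Z_i$ is a sum of $n^2$ copies of each $X^l$, all copies being independent. For $|J|\le\theta d$ let $\lambda^l$ be the difference of two copies of $X^l$ that are conditionally independent given $[4^nX^l]_J$, with $\lambda^1,\dots,\lambda^k$ independent. Since $[4^nX^l]_J$ takes at most $S^{(2r\theta W+o(1))d}$ values, every set $C\subseteq M$ satisfies
\begin{equation}\label{eq:diff}
\PP(\lambda^l\in C)\le S^{(2r\theta W+o(1))d}\max_v\frac{|A_l\cap(v+C)|}{|A_l|}.
\end{equation}

\begin{lemma}\label{lem:entropy}
Fix $D>0$. Suppose that for every $J$ with $|J|\le\theta d$ we have $\prod_j|\lambda^1_j\wedge\dots\wedge\lambda^k_j|\ge S^{-Dd}$ with probability at least $1/2$. Then $h([Z]_J)\ge\theta(kW-5D)$ for some $J$ with $|J|=\lfloor\theta d\rfloor$.
\end{lemma}

\begin{proof}
We build $J$ one index at a time. Each factor of the product is at most $4$, so when the inequality holds, at most $d/4$ factors are below $S^{-5D}$. Given $J$, we can therefore choose $j\notin J$ whose factor is at least $S^{-5D}$ with probability at least $1/4$.

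Let $\tilde Z$ be obtained from $Z$ by rounding every copy of $X^l$ down to a multiple of $4^{-n}$. Its blocks are within $O(1)$ of those of $Z$. Condition on $[4^nX^l]_J$ for all the copies, which determines $[\tilde Z]_J$, and bound entropy from below by collision probability. We find that adding $j$ to $J$ increases $H([\tilde Z]_J)$ by at least $-\log\PP(|Z'_j|\le O(1))$, where $Z'$ is formed like $Z$ from copies of the $\lambda^l$. Put $\varphi_l(\xi)=\E\cos2\pi\ip{\xi,\lambda^l_j}\ge0$. By Esseen's inequality \cite[Lemma 7.17]{TV}, this probability is
\[
\ll\int_{|\xi|\le1/10}\prod_{i<n}\prod_{l\le k}\varphi_l(2^i\xi)^{n^2}\,d\xi.
\]

If $\sum_{i,l}(1-\varphi_l(2^i\xi))\ge n^{-1/2}$, the integrand is at most $\exp(-n^{3/2})$. For any other $\xi$, w.h.p.\ all the numbers $2^i\ip{\xi,\lambda^l_j}$ are at distance less than $1/4$ from $\Z$. As $|\ip{\xi,\lambda^l_j}|<1/4$, induction on $i$ then gives $|\ip{\xi,\lambda^l_j}|<2^{-n}$. For given $\lambda^l_j$, the $\xi$ satisfying these inequalities have volume $\ll2^{-kn}/|\lambda^1_j\wedge\dots\wedge\lambda^k_j|$. By Fubini's theorem and the choice of $j$, the integral is $\ll2^{-kn}S^{5D}$. So each step adds at least $(kW-5D-o(1))\log S$ to the entropy.
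\end{proof}

\begin{proposition}\label{prop:large}
There is no sequence of totally real fields with $d\to\infty$ and $S\to\infty$ that have universal lattices of rank $r$.
\end{proposition}

\begin{proof}
We will choose a submodule and a position extremally, show that the count there is exactly linear, and deduce that it comes from a line.

For a submodule $M$ let $\phi_M(a)$ be the minimum of $n_M(x)$ over positions with $\bar x=a$. It is attained, as we can minimize $|M(x)|$ for each field. The function $\phi_M$ is Lipschitz, and $\phi_M(a)/a$ is non-decreasing for $a>0$ by convexity. Let $c_M$ be the limit of this ratio as $a\to0$, so that $n_M(x)\ge c_M\bar x$ for all $x$. By \eqref{eq:kernel}, $c_L\ge2$. Choose $M$ of least rank with $c_M>0$.

If some non-zero $u\in M$ had $e(u)<0$, then \eqref{eq:kernel} would give $c_{M\cap u^\perp}=c_M$. So $e(u)\ge0$ for all such $u$. Equality holds when $\Nm Q(u)$ is least, because $M(x)\ne\{0\}$ whenever $\bar x>0$. For this $u$ we get $0=c_{M\cap u^\perp}\ge c_M-1$, so $c_M\le1$. Put $k=1$ if $c_M<1$, and $k=2$ if $c_M=1$. As $c_M<k$, there is $b>0$ at which $\phi_M$ is differentiable with $\phi_M'(b)<k$. Choose $x$ with $\bar x=0$ and $n_M(x+b)=\phi_M(b)$.

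Put $M_0=M$. As long as $n_{M_i}(x+a)>0$ for all $a>0$, choose a non-zero $u_i\in M_i$ with $\Nm Q(u_i)$ least, so that $e(u_i)=0$, and put $M_{i+1}=M_i\cap u_i^\perp$. Let $u_t$ be the last vector chosen. We claim that $c_M=1$, and that for some $a>0$ the set $M(x+a)$ meets only $S^{o(d)}$ classes modulo $M_t$.

\medskip

Suppose not. For small $a>0$ we apply Lemma \ref{lem:entropy} with $y=x+a$, $W=b-a$, $D=3a$ and $A_1=M_t(y)$. If $k=2$, we take for $A_2$ a set of representatives of $M(y)$ modulo $M_t$. These sets have at least $S^{cd}$ elements, for some $c>0$ depending on $a$. Let $\theta$ be small in terms of $c$. By \eqref{eq:diff}, w.h.p.\ $\lambda^1\ne0$, and then $\prod_j|\lambda^1_j|\ge S^{-(a+o(1))d}$ in the rescaled blocks.

Let $k=2$. The class of $v$ modulo $M_t$ is determined by the integers $2B(v,u_i)$ for $i<t$. In a box $\cO(y')$, only $S^{o(d)}$ elements have absolute norm at most $S^d$. Indeed, sorting the non-zero ones by the dyadic sizes of their conjugates puts them into $O(\log S)^d$ boxes, each of which has $S^{o(d)}$ points by Lemma \ref{lem:sharp}. So by \eqref{eq:diff}, w.h.p.\ $|\Nm(2B(\lambda^2,u_i))|>S^d$ for some $i<t$. The rescaled components of the $\lambda^2_j$ along the blocks of $u_i$ then have product at least $S^{-(a+o(1))d}$. As $\lambda^1\perp u_i$, we get $\prod_j|\lambda^1_j\wedge\lambda^2_j|\ge S^{-(2a+o(1))d}$.

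Thus Lemma \ref{lem:entropy} applies for both values of $k$, and with \eqref{eq:round} it gives
\[
\theta\bigl(k(b-a)-15a\bigr)\le\phi_M(b)-\phi_M\bigl(b-\theta(b-a)\bigr).
\]
Letting $\theta\to0$ and then $a\to0$ yields $k\le\phi_M'(b)$. This contradiction proves the claim.

\medskip

Choose $a\in(0,1/2)$ so small that $M(x+3a)$ meets $S^{o(d)}$ classes modulo $M_t$, and that $n_{M_{t+1}}(x+3a)=0$. By \eqref{eq:kernel} and $c_M=1$,
\begin{equation}\label{eq:linear}
n_M(x')=(\bar x')^+\qquad\text{for all positions }x'\le x+3a.
\end{equation}
Now take $y=x+a$, $k=2$, $A_1=A_2=M(y)$ and $D=2$. Let $W=ma>10$ with $m$ an integer, and let $\theta$ be so small that $2r\theta W\le a/10$. Put $n=m\lfloor a\log_2S\rfloor$ and $N=2^{n/m}$. Then $Z=\sum_{i<m}N^iY_i$, where the $Y_i\in M(x+2a)$ are independent, and $h(Y_i)\ge2a$ by \eqref{eq:convex}. Let $|J|=\lfloor\theta d\rfloor$. From \eqref{eq:linear}, and \eqref{eq:round} at the positions $y-ia$, we obtain
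\[
h([N^iY_i]_J)=\theta(i+1)a,\qquad h([N^iY_i+N^{i+1}Y_{i+1}]_J)\le\theta(i+2)a=h([N^{i+1}Y_{i+1}]_J).
\]
Independent random elements of an abelian group satisfy $H(U+V+V')+H(V)\le H(U+V)+H(V+V')$ \cite{KV}, and rounding changes these entropies by $O(d)$ only. So adding $N^iY_i$ to $\sum_{i'>i}N^{i'}Y_{i'}$ does not increase $h([\,\cdot\,]_J)$. Hence $h([Z]_J)\le\theta W<\theta(2W-5D)$, and the hypothesis of Lemma \ref{lem:entropy} must fail.

By \eqref{eq:gram}, vectors that are independent over $K$ have $\prod_j|\lambda^1_j\wedge\lambda^2_j|\ge S^{-(1+2a+o(1))d}>S^{-Dd}$. So for some $J$ the vectors $\lambda^1$ and $\lambda^2$ are dependent over $K$ with probability at least $1/2$. As $\lambda^1\ne0$ w.h.p., some $K$-line contains $\lambda^2$ with probability at least $1/3$. By \eqref{eq:diff}, the intersection $R$ of this line with $M$ has $n_R(x+a)\ge0.9a$. Since $n_R(x)=0$, convexity gives $n_R(x+2)\ge1.8$.

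On the other hand, choose a non-zero $u\in R(x+a)$ and write $R=\mathfrak au$. Then $\mathfrak a^2Q(u)\subseteq\OK$, so $\OK u$ has index at most $(\Nm Q(u))^{1/2}$ in $R$. Lemma \ref{lem:sharp} gives $n_{\OK u}(x+2)=1-e(u)$. Therefore $n_R(x+2)\le(1-e(u))+(\frac12+e(u))=1.5$, a contradiction.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:capacity}]
Choose $\sigma=e^{t_0}<e^{t_1}<\liminf S/\sqrt{4\pi e}$. The most likely element of a class $z+\Lambda_x$ is the one in the Voronoi cell, so $z$ lies in this cell with probability at least $\PP(\lambda=0)$. By Proposition \ref{prop:decode} this is $1-o(1)$ on average over $\Omega$. Finally $\Lambda_{x+t}=e^{-t}\Lambda_x$, and the Gaussian measure of a Voronoi cell increases when the variance decreases.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that there is a sequence of fields with $d\to\infty$ that have universal lattices $L$ of a fixed rank. By Proposition \ref{prop:large}, $S$ is bounded, and we may assume that it converges to $S_0$. Odlyzko's bound $\rd_K\ge4\pi e^{1+\gamma}-O(d^{-2/3})$ for totally real fields \cite{Od} gives $S_0>7.799$. Since
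\[
4\pi e=34.1589\ldots<34.1596<4.38\cdot7.799,
\]
we can choose $b>S_0$ and $\sigma^2<S_0^2/(4\pi e)$ with $b\le4.38\,\sigma^2$.

The map $x\mapsto2x$ preserves the measure on $\T$. So we can choose $x\in\T$ for each field such that Theorem \ref{thm:capacity} holds at $x$ and Proposition \ref{prop:cone} holds at $2x$. The lattices $\Lambda=\sigma^{-1}\Lambda_x$ then satisfy the hypotheses of Proposition \ref{prop:theta}, the bound on their minima coming from \eqref{eq:gram}. But by universality
\[
\sum_{v\in\Lambda}e^{-|v|^2/4.38}\ge\sum_{v\in L}\exp\Bigl(-\frac1b\sum_je^{-2x_j}\sigma_j(Q(v))\Bigr)\ge\sum_{\alpha\in\OK,\ \alpha\succ0}\exp\Bigl(-\frac1b\sum_je^{-2x_j}\sigma_j(\alpha)\Bigr)\longrightarrow\infty,
\]
which contradicts Proposition \ref{prop:theta}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:finite}]
In each case Theorem \ref{thm:main} bounds the degree. In a fixed degree, the set in \pr{cor:rd} is finite by Hermite's theorem, the set in \pr{cor:lift} by \cite[Thm. 2]{KY}, and the set in \pr{cor:four} by the last corollary of \cite[\S5]{KY}.
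\end{proof}

\end{document}
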